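# The logarithmic dense frontier: nonnegative tensor norms and densest subhypergraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Kawase and Miyauchi showed that the upper convex hull of the points $(|S|,w(S))$ of a graph can be computed in polynomial time. This solves the densest subgraph problem for concave size functions. For convex size functions such as $|S|^\alpha$, their algorithm loses a polynomial factor.

We show that the *logarithmic* hull, formed by the points $(\log|S_1|,\dots,\log|S_r|,\log e(S_1\times\dots\times S_r))$ of an $r$-partite hypergraph, can be approximated within $\varepsilon\log n$ in polynomial time. This gives an $O(n^\varepsilon)$-approximation for every $p\to q$ norm of a nonnegative matrix, including the hypercontractive norms, and for the analogous norms of nonnegative tensors.

The same method gives worst-case approximations for Densest $k$-Subhypergraph and Minimum $p$-Union that match the log-density threshold in every fixed rank. It also lowers the exponent for Max 2-CSP from $1/3$ to $0.293$, and the worst-case exponent for $w(S)/|S|^\alpha$ from $1/4$ to $0.091$.

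## 1. Results

How well can one find dense sets when size is penalized more than linearly? Kawase and Miyauchi [1] study this question for graphs. It also underlies several well-known problems for which only polynomial approximation ratios were known.

Throughout, $r\ge2$ and $\varepsilon>0$ are arbitrary constants. All algorithms are deterministic and run in polynomial time.

### Nonnegative matrices and tensors

For a tensor $T\in\mathbb R_{\ge0}^{n\times\dots\times n}$ of order $r$ and exponents $p_1,\dots,p_r\in[1,\infty]$, let
$$\|T\|=\max\{T(z^1,\dots,z^r):\ \|z^i\|_{p_i}=1\text{ for all }i\}.$$

**Theorem 1.** One can find nonempty sets $S_1,\dots,S_r$ with
$$\frac{T(\mathbf 1_{S_1},\dots,\mathbf 1_{S_r})}{\prod_i|S_i|^{1/p_i}}\ \ge\ \Omega(n^{-\varepsilon})\,\|T\|.$$
In particular, the following have $O(n^\varepsilon)$-approximations:

- $\|A\|_{p\to q}$, for every nonnegative matrix $A$ with at most $n$ rows and columns and all $p,q\in[1,\infty]$;
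- the maximum over the unit sphere of an $n$-variate form of degree $r$ with nonnegative coefficients.

For nonnegative matrices the case $p\ge q$ is tractable. Bhaskara and Vijayaraghavan [3] raised the hypercontractive case $p<q$ and related it to Densest $k$-Subgraph. To my knowledge, the best ratios there were the polynomial ones known for arbitrary matrices: $O(n^{3-2\sqrt2})$ uniformly in $p,q$ [4], and those of [5] for $2\to q$.

For forms with nonnegative coefficients, the best polynomial-time ratio was $O(n^{r/4-1/2})$, due to Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani [6]. They also proved polynomial integrality gaps for natural relaxations. Barak, Kelner and Steurer [7] gave an additive guarantee.

### Dense subhypergraphs

*Densest $k$-Subhypergraph* asks for $k$ vertices containing the most edges. *Minimum $p$-Union* asks for the fewest vertices containing $p$ edges.

**Theorem 2.** In $n$-vertex hypergraphs with edges of size at most $r$:

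- Densest $k$-Subhypergraph has an $O(n^{(r-1)/4+\varepsilon})$-approximation.
- Minimum $p$-Union has an $O\big(n^{(\sqrt r-1)/(\sqrt r+1)+\varepsilon}\big)$-approximation.

Both exponents are optimal under the Hypergraph Dense versus Random conjecture of Chlamtáč, Dinitz and Makarychev [12]; see Section 4.3. Chlamtáč and Manurangsi [13] proved Sherali–Adams integrality gaps at the same threshold.

Matching algorithms were known for $r=2$ [2, 11]. For $r=3$, Chlamtáč, Dinitz, Konrad, Kortsarz and Rabanca [8] obtained exponents $0.698$ and $2/5$, and the preprint [9] announces about $0.618$ for the first problem. Our exponents are $1/2$ and $2-\sqrt3<0.268$. For general $r$, Taylor [10] obtained the exponent $\frac{r-1}{2}-\frac1{2r}$ for the first problem.

### Convex size functions

**Theorem 3.** For $1<\alpha<2$, maximizing $w(S)/|S|^\alpha$ in an edge-weighted graph has an $O(n^{c(\alpha)+\varepsilon})$-approximation, where
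$$c(\alpha)=\frac{(\alpha-1)(2-\alpha)}{(1+\sqrt{\alpha-1})^2}<0.091 .$$

The exponent in [1] is $(\alpha-1)(2-\alpha)$, which can be as large as $1/4$. For the two-sided objective $w(S,S')/(|S||S'|)^{\alpha/2}$, Theorem 1 gives the ratio $O(n^\varepsilon)$.

### Constraint satisfaction

**Theorem 4.** Max 2-CSP has an $O(n^{1-1/\sqrt2+\varepsilon})$-approximation, where $n$ is the number of (variable, label) pairs.

Here $1-1/\sqrt2<0.293$. The best previous ratio I know of for general constraints is the $O(n^{1/3})$ of Charikar, Hajiaghayi and Karloff [14]. Better ratios are known for projection games [15], and we do not improve those.

### Method

All four theorems follow from Theorem 5. It produces a polynomial-size list of nested chains of product sets with the following property. For every subhypergraph $H$, some chain has, *in geometric mean*, almost as many edges as $H$ and hardly more vertices in each coordinate.

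The algorithm guesses vertices and filters by degree, in the spirit of the caterpillar algorithm of [2]. The analysis uses peeling, as in [1], and a density-increment argument with a potential $|H\cap B|/e(B)^t$. The main new step is to sweep $t$ from $0$ to $1$ and compare consecutive sets one coordinate at a time. The sweep was suggested by an analogy with Harder–Narasimhan filtrations. The proofs of Theorems 1–5 are self-contained.

## 2. The chain theorem

Let $|V|=n$, and let $E\subseteq V^r$ be a nonempty set of *edges*. A *box* is a set $B=B_1\times\dots\times B_r$ with *sides* $B_i\subseteq V$. Put $e(B)=|E\cap B|$. The *degree* in $B$ of a vertex $v\in B_i$ is the number of edges in $B$ whose $i$th coordinate is $v$. For $H\subseteq E$, let $\pi_iH$ be the set of $i$th coordinates of edges of $H$.

Fix an integer $m\ge2$, and put
$$\delta=1/m^2,\qquad t_j=j/m .$$
In the applications, $m$ is a sufficiently large multiple of $r/\varepsilon$. **From now on $\log$ has base $n$.** We assume that $n$ is large in terms of $r$ and $m$; smaller instances affect only the implied constants. A *dyadic class* is an interval between consecutive powers of two.

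### 2.1 Splitting into regular boxes

Call $B$ *regular* if $e(B)>0$ and, for every $i$, each vertex of $B_i$ has degree at most $2n^\delta e(B)/|B_i|$ in $B$.

We define lists of boxes $\mathcal L_j(B)$ for $j=m,m-1,\dots,1$, in this order. At each level $j<m$ we allow a *refiner*. This is a deterministic polynomial-time procedure that partitions any box into at most $\operatorname{polylog}n$ boxes. It may call $\mathcal L_{j+1}$. Unless stated otherwise, the refiner returns its input unchanged.

The procedure $\mathrm{Split}_j(B)$ returns nothing if $e(B)=0$. Otherwise it works as follows.

1. Discard the vertices of degree zero. Partition each side by the dyadic class of the degree in $B$. This gives $\operatorname{polylog}n$ boxes.
2. Apply the level-$j$ refiner to each of these boxes.
3. For each resulting piece $A$, output $A$ if $e(A)\ge n^{-\delta}e(B)$. Otherwise output the boxes of $\mathrm{Split}_j(A)$.

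We call the output boxes *cells*. They lie in $B$ and cover $E\cap B$, and each is a piece returned by the refiner.

Every cell is regular. Indeed, suppose $A$ is output directly in step 3. The degrees in $B$ of the vertices of $A_i$ are within a factor of two of each other. Hence each is at most $2e(B)/|A_i|\le2n^\delta e(A)/|A_i|$, and degrees in $A$ are no larger.

The recursion has depth $O(r/\delta)$, so there are at most $Q=\operatorname{polylog}n$ cells. Since $n$ is large, we may assume $2rQ\le n^\delta$.

### 2.2 The algorithm

Let $\mathcal L_m(B)$ be the list of single-point boxes $\{v_1\}\times\dots\times\{v_r\}$ with $(v_1,\dots,v_r)\in E\cap B$.

For $j<m$, a *level-$j$ move* from a box $A$ has three steps:

1. Choose $A'\in\mathcal L_{j+1}(A)$ and a coordinate $i$.
2. Replace the side $A_i$ by $A'_i$, keeping the other sides of $A$.
3. Apply $\mathrm{Split}_j$ to the resulting box and choose a cell.

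Let $\mathcal L_j(B)$ be the list of all boxes reachable from a cell of $\mathrm{Split}_j(B)$ in at most $2rm^2$ level-$j$ moves. Every box in $\mathcal L_j(B)$ is a regular sub-box of $B$.

A *chain* is a sequence $B^1\supseteq\dots\supseteq B^m$ with $B^j\in\mathcal L_j(B^{j-1})$, where $B^0=V^r$.

If the lists at level $j+1$ have size at most $L$, then those at level $j$ have size at most $(2rQL)^{2rm^2+1}$. By downward induction, **all chains can be enumerated in polynomial time**. The exponent is $(rm)^{O(m)}$ for the refiners used in this paper.

### 2.3 The guarantee

For a chain, write $e_j=\log e(B^j)$ and $x_{j,i}=\log|B^j_i|$. Then $e_m=x_{m,i}=0$. Regularity and nesting show that average degrees are almost nonincreasing:
$$e_l-x_{l,i}\le e_j-x_{j,i}+2\delta\qquad(1\le j\le l\le m).\tag{1}$$
For any sequence with $z_m=0$, summation by parts gives
$$\bar z:=\frac1m\sum_{j=1}^m z_j=\sum_{j=1}^{m-1}t_j(z_j-z_{j+1}).\tag{2}$$

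**Theorem 5.** For any choice of refiners and every nonempty $H\subseteq E$, there is a chain such that
$$\bar e\ge\log|H|-\frac{r+1}m,\qquad \bar x_i\le\log|\pi_iH|+\frac4m\quad\text{for all }i.\tag{3}$$
Moreover, for all $i$ and $1\le J\le m$,
$$\sum_{j=J}^{m-1}t_j(x_{j,i}-x_{j+1,i})\le\log|\pi_iH\cap B^J_i|+\frac4m.\tag{4}$$

**Proof.** We construct the chain together with nonempty edge sets $H_j\subseteq G_j\subseteq H\cap B^j$. Start with $G_0=H_0=H$.

*Choosing $B^j$.* For $1\le j<m$ and a box $A$ meeting $H_{j-1}$, define
$$\Phi_j(A)=\log|H_{j-1}\cap A|-t_j\log e(A)\ \in[-r,r].$$
Start at the cell of $\mathrm{Split}_j(B^{j-1})$ containing the most edges of $H_{j-1}$. While some level-$j$ move increases $\Phi_j$ by more than $\delta$, make such a move. There are at most $2r/\delta=2rm^2$ moves, so the final box $B^j$ lies in $\mathcal L_j(B^{j-1})$. For $j=m$, let $B^m$ consist of any one edge of $H_{m-1}$.

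*Choosing $G_j$ and $H_j$.* Put $G_j=H_{j-1}\cap B^j$. Obtain $H_j$ from $G_j$ by peeling: whenever a vertex is the $i$th coordinate of at least one but fewer than $|G_j|/(2r|\pi_iG_j|)$ remaining edges, delete those edges. Each coordinate accounts for at most $|G_j|/(2r)$ deletions, so $|H_j|\ge|G_j|/2$.

Write $h_j=\log|G_j|$.

*The edge bound.* For $j<m$, the starting cell at level $j$ contains at least $|G_{j-1}|/(2Q)$ edges of $H_{j-1}$ and at most $e(B^{j-1})$ edges of $E$. The moves only increase $\Phi_j$, so $h_j-t_je_j\ge h_{j-1}-\delta-t_je_{j-1}$. That is,
$$h_{j-1}-h_j\le t_j(e_{j-1}-e_j)+\delta .$$
This also holds for $j=m$, because $h_m=e_m=0$, $t_m=1$ and $h_{m-1}\le e_{m-1}$. Summing over $j=1,\dots,m$ and using $e_0\le r$ gives
$$\log|H|\le\frac1m\sum_{j=0}^{m-1}e_j+\frac1m\le\bar e+\frac{r+1}m .$$

*The vertex bound.* Fix $i$, and write $x_j=x_{j,i}$ and $u_j=\log|\pi_iG_j|$. For $1\le j<m$, let $A$ be the box $B^j$ with its $i$th side replaced by $B^{j+1}_i$. Since $B^j$ is regular,
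$$\log e(A)\le e_j-x_j+x_{j+1}+2\delta .$$

Every vertex of $\pi_iG_{j+1}$ lies in $\pi_iH_j\cap B^{j+1}_i$. By the peeling, it is the $i$th coordinate of at least $|G_j|/(2r|\pi_iG_j|)$ edges of $H_j$, and all these edges lie in $A$. Hence some cell $C$ of $\mathrm{Split}_j(A)$ satisfies
$$\log|H_{j-1}\cap C|\ge h_j-u_j+u_{j+1}-\log(2rQ)\ge h_j-u_j+u_{j+1}-\delta .$$

Since $B^{j+1}\in\mathcal L_{j+1}(B^j)$, the cell $C$ is one level-$j$ move away from $B^j$. Therefore $\Phi_j(C)\le\Phi_j(B^j)+\delta=h_j-t_je_j+\delta$. Combining this with the last two displays and $e(C)\le e(A)$ gives
$$t_j(x_j-x_{j+1})\le u_j-u_{j+1}+4\delta .$$

Sum over $j=J,\dots,m-1$, and use $u_m=0$ and $\pi_iG_J\subseteq\pi_iH\cap B^J_i$. This proves (4). Taking $J=1$ and applying (2) completes the proof of (3). ∎

Taking logarithms and averaging over $j$ gives the following consequence of (3).

**Corollary 6.** Let $a_1,\dots,a_r\in[0,1]$. Suppose the chain given by Theorem 5 for $H$ satisfies $e(B^j)\le\rho\prod_i|B^j_i|^{a_i}$ for all $1\le j\le m$. Then
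$$|H|\le n^{(5r+1)/m}\,\rho\prod_i|\pi_iH|^{a_i}.$$

## 3. Proof of Theorem 1

Scale $T$ so that its largest entry is $1$. Then $\|T\|\ge1$. Take optimal nonnegative unit vectors $z^1,\dots,z^r$; their entries are at most $1$.

In the expansion of $T(z^1,\dots,z^r)$, the terms having some factor at most $n^{-r}/2$ contribute at most $1/2$ in total. Group the other terms by the dyadic classes of their $r+1$ factors. The largest group gives powers of two $w,\tau_1,\dots,\tau_r$ and sets
$$E_w=\{v\in V^r:w<T_v\le2w\},\qquad U_i=\{u:\tau_i<z^i_u\le2\tau_i\}$$
such that $H=E_w\cap\prod_iU_i$ satisfies $w|H|\prod_i\tau_i\ge\|T\|/\operatorname{polylog}n$. Since $z^i$ is a unit vector, $\tau_i\le|U_i|^{-1/p_i}$. Thus
$$\frac{w|H|}{\prod_i|\pi_iH|^{1/p_i}}\ge\frac{\|T\|}{\operatorname{polylog}n}.$$

The algorithm enumerates all chains of $E_w$ for each of the $O(\ln n)$ possible values of $w$. By Corollary 6 with $a_i=1/p_i$, some box $B$ in one of these chains satisfies
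$$\frac{T(\mathbf 1_{B_1},\dots,\mathbf 1_{B_r})}{\prod_i|B_i|^{1/p_i}}\ge\frac{w\,|E_w\cap B|}{\prod_i|B_i|^{1/p_i}}\ge\frac{\|T\|}{n^{(5r+1)/m}\operatorname{polylog}n}.$$
Return the best box. Here and below, it suffices to evaluate objectives within a factor of two.

The norm $\|A\|_{p\to q}$ is the case $r=2$, with exponents $p$ and the conjugate of $q$.

For a form $f$ with nonnegative coefficients, let $T$ be its symmetric tensor and take all $p_i=2$. The maximum of $f$ on the sphere is at most $\|T\|$. Let $y^1,\dots,y^r$ be the normalized indicator vectors found above, and put $y=\frac1r\sum_iy^i$. Then $\|y\|_2\le1$, and nonnegativity gives $f(y)\ge r^{-r}T(y^1,\dots,y^r)$. ∎

## 4. Proof of Theorem 2

Encode each nonempty hyperedge as one $r$-tuple listing its vertices, with repetitions if necessary. For $U\subseteq V$, let $e(U)=e(U^r)$ be the number of hyperedges inside $U$.

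### 4.1 Finding a small dense set

**Proposition 7.** Given an integer $K=n^\kappa\in[1,n]$, one can find a nonempty set $U$ with $|U|\le2rK$ such that, for every nonempty $S\subseteq V$,
$$\frac{e(U)}{|U|}\ge\Omega(n^{-\varepsilon})\,\frac{e(S)}{|S|^{1+(r-1)(1-\kappa)}}.$$

**Proof.** For $\rho\ge1$, call a box $C$ a *witness* if its sides have size at most $2K$ and $e(C)>\frac\rho2\max_i|C_i|$. We describe a run that either finds a witness or establishes
$$e(S)\le n^\varepsilon\rho\,|S|^{1+(r-1)(1-\kappa)}\quad\text{for all }S.\tag{5}$$

This suffices. A single edge is a witness for $\rho=1$, and no witness exists for $\rho\ge2n^r$. Take the largest power of two $\rho$ for which a witness is found, and let $U$ be the union of its sides. Then $e(U)/|U|\ge\rho/(2r)$, while (5) holds with $2\rho$ in place of $\rho$.

*The refiner.* Let $Y(B)=\{i:|B_i|>K\}$ be the set of *large* coordinates of $B$. Call $B$ *small* if $Y(B)=\emptyset$. Call $B$ *clean at level $j$* if it is small, or if every small $A\in\mathcal L_{j+1}(B)$ satisfies
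$$e(A)\le\rho\max_{i\in Y(B)}|A_i|.\tag{6}$$
The level-$j$ refiner will either partition its input into clean boxes or find a witness, which ends the run.

A small input is returned unchanged. For any other input $B$, set $Y=Y(B)$, $R=B$ and $\sigma=0$. While $Y(R)=Y$ and $R$ is not clean, do the following:

- choose a small $A\in\mathcal L_{j+1}(R)$ violating (6);
- replace $R_i$ by $R_i\setminus A_i$ for every $i\in Y$;
- add $\max_{i\in Y}|A_i|$ to $\sigma$.

The chosen boxes are pairwise disjoint, so together they contain more than $\rho\sigma$ edges. If $\sigma$ reaches $K$, then at that moment $K\le\sigma<2K$. The smallest box containing all the chosen boxes then has every side of size at most $\sigma$, so it is a witness.

Otherwise the loop ends within $K$ steps, with $|B_i\setminus R_i|<K$ for all $i\in Y$. Partition $B$ by choosing $R_i$ or $B_i\setminus R_i$ for each $i\in Y$. Every piece is clean or has fewer large coordinates than $B$. Recursing on the pieces that are not clean gives at most $2^{r^2}$ clean pieces.

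*Trimming.* Enumerate all chains using these refiners, and suppose no witness appears. Then each $B^j$ with $1\le j<m$ is clean at level $j$.

Trim every box $B$ in every chain: on each large side in turn, keep the $K$ vertices of highest current degree. The trimmed box is small and has at least $e(B)\prod_{l\in Y(B)}K/|B_l|$ edges.

Suppose that no trimmed box is a witness. Then $e(B)\le\rho\max_i|B_i|$ for every small box $B$ in a chain. For any other box $B$ in a chain and any $i\in Y(B)$,
$$e(B)\le\rho|B_i|\prod_{l\in Y(B)\setminus\{i\}}\frac{|B_l|}K\le\rho|B_i|\prod_{l\ne i}|B_l|^{1-\kappa}.\tag{7}$$
The last step uses $|B_l|^\kappa\le n^\kappa=K$.

*One coordinate works for a whole chain.* Fix a chain, and let $B^J$ be its first small box. We choose $i$ with $e(B^J)\le\rho|B^J_i|$. If $J=1$, take the largest side. If $J>1$, the cleanliness of $B^{J-1}$ gives such an $i$ in $Y(B^{J-1})$.

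For $1\le j<J$ we have $i\in Y(B^j)$, so (7) applies. For $j\ge J$, inequality (1) gives $e(B^j)\le n^{2\delta}\rho|B^j_i|$. Hence, for all $1\le j\le m$,
$$e(B^j)\le n^{2\delta}\rho\,|B^j_i|\prod_{l\ne i}|B^j_l|^{1-\kappa}.$$
Corollary 6, applied to $H=E\cap S^r$, now gives (5). ∎

### 4.2 The two problems

We finish with standard greedy arguments (compare [8]). Apply Proposition 7 repeatedly, each time collecting the edges inside $U$ and deleting them from the hypergraph.

**Densest $k$-Subhypergraph.** If $k<r$, use brute force. Otherwise take $K=k$, and stop when the sizes of the sets $U$ sum to at least $k$ or no edges remain. Their union has at most $(2r+1)k$ vertices.

If half the edges of an optimal solution have been deleted, the union contains at least $\mathrm{OPT}/2$ edges. Otherwise every round had
$$e(U)/|U|\ge\Omega(n^{-\varepsilon})\,\mathrm{OPT}/k^{1+(r-1)(1-\kappa)}.$$
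In both cases the union contains $\Omega(\mathrm{OPT}\cdot n^{-(r-1)\kappa(1-\kappa)-\varepsilon})$ edges.

Split the union into $O(r^2)$ blocks of size at most $\lfloor k/r\rfloor$, keep the best $r$ blocks, and pad to size $k$. Each edge meets at most $r$ blocks, so this loses a constant factor. Finally, $\kappa(1-\kappa)\le1/4$.

**Minimum $p$-Union.** Let an optimal set $S$ have size $n^\beta$. We try all $K$, and in particular $K=\lceil n^{\kappa_0}\rceil$ with
$$\kappa_0=\frac{r\beta}{1+(r-1)\beta}\le1 .$$
For this choice, $|S|^{1+(r-1)(1-\kappa)}\le n^{\kappa_0}\le K$.

If $p'$ more edges are needed, then $S$ still contains at least $p'$ edges. So the next round collects $\Omega(n^{-\varepsilon}p'|U|/K)$ edges. The remaining demand therefore decays exponentially in the total size of the sets chosen, and we collect $p$ edges using $O(n^\varepsilon K\ln n)$ vertices. With $z=1+(r-1)\beta$,
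$$\kappa_0-\beta=\frac{r+1-z-r/z}{r-1}\le\frac{(\sqrt r-1)^2}{r-1}=\frac{\sqrt r-1}{\sqrt r+1}.$$
Rescaling $\varepsilon$ absorbs the logarithm. ∎

### 4.3 Conditional optimality

Let $0<b<a<r-1$ and $k^{1+b}\le n^{(1+a)/2}$. The conjecture of [12] says that no polynomial-time algorithm distinguishes between:

- a random $r$-uniform hypergraph with edge probability $n^{a-(r-1)}$;
- an adversarial hypergraph in which some $k$ vertices span $\Theta(k^{1+b})$ edges.

Take $k=n^\kappa$ with $\kappa\le1/2$, and $a=(r-1)\kappa$. In the random case, a set of $s\le n^{1-\kappa}$ vertices spans at most $s$ edges in expectation. By a Chernoff bound and a union bound, with high probability every such set spans $O(s\ln n)$ edges.

For $\kappa=1/2$, this gives a gap of $\Omega(k^b/\ln n)$ for Densest $k$-Subhypergraph. For $\kappa=1/(1+\sqrt r)$ we have $k^{1+a}=n^{1-\kappa}$, so the same gap holds for Minimum $p$-Union with $p=\Theta(k^{1+b})$. As $b\to a$, the exponent of the gap tends to $(r-1)\kappa^2$. In each case this is the exponent in Theorem 2.

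## 5. Proof of Theorem 3

Put $\gamma=\alpha-1$ and $\theta=1-\gamma$. An optimal set has weight at least the largest edge weight $w_{\max}$. So discarding edges lighter than $w_{\max}/n^2$ loses at most a factor of two. Treating each remaining dyadic weight class separately loses a factor $O(\ln n)$. We may thus assume that the graph is unweighted. Orient its edges arbitrarily to obtain $E\subseteq V^2$.

For a box $B$ with side sizes $s\le s'$, keep the $s$ vertices of highest degree on the larger side. This gives at most $2s$ vertices spanning at least $e(B)s/s'$ edges. Their objective value is at least $\frac14e(B)/(s's^\gamma)$.

Let $n^v$ be the maximum of $e(B)/(s's^\gamma)$ over all boxes in all chains. The algorithm achieves at least $n^v/4$. Single edges show that $v\ge0$.

Take the chain given by Theorem 5 for the edges of an optimal set. Write $x_j=x_{j,1}$ and $y_j=x_{j,2}$, and define
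$$p_j=e_j-y_j-\gamma x_j-v,\qquad q_j=e_j-x_j-\gamma y_j-v .$$
By the definition of $v$, we have $\min(p_j,q_j)\le0$ for every $j$. By (3),
$$\log\mathrm{OPT}-v\le\min(\bar p,\bar q)+11/m .$$
It therefore suffices to show that $\ell:=\min(\bar p,\bar q)-2\delta$ is at most $c(\alpha)$. Assume $\ell>0$.

Let $j$ maximize $q_j$ and let $l$ maximize $p_l$. By symmetry, assume $j\le l$. Since $q_j>0$, we have $p_j\le0$, and so
$$q_j=p_j+\theta(y_j-x_j)\le\theta(1-x_j).$$
Next use $e_l-y_l\le x_l$ and $v\ge0$, then (1), and then $p_j\le0$:
$$p_l\le\theta(e_l-y_l-v)\le\theta(e_j-y_j-v)+2\delta\le\theta\gamma x_j+2\delta .$$

Let $\tau$ be the fraction of indices at which $p$ is positive. At those indices $q$ is nonpositive. Therefore
$$\ell\le\theta\gamma\,\tau x_j,\qquad \ell\le\theta(1-\tau)(1-x_j).$$
By Cauchy–Schwarz,
$$\sqrt{\frac{\ell}{\theta\gamma}}+\sqrt{\frac\ell\theta}\le\sqrt{\tau x_j}+\sqrt{(1-\tau)(1-x_j)}\le1 .$$
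Thus $\ell\le\theta\gamma/(1+\sqrt\gamma)^2=c(\alpha)$.

With $g=\sqrt\gamma$ we have $c(\alpha)=g^2(1-g)/(1+g)$. This is largest at $g=(\sqrt5-1)/2$, where it equals $0.0901\ldots$ ∎

## 6. Proof of Theorem 4

An instance has at most one constraint on each pair of variables, and the goal is to satisfy as many constraints as possible. Let $V$ be the set of (variable, label) pairs. Orient each constraint, and let $E\subseteq V^2$ consist of all satisfying pairs.

Call a box $C$ *consistent* if each of its sides contains at most one label of each variable. Every assignment gives a consistent box with the same value. Conversely, given a consistent box $C$, let each variable take its label from a randomly chosen side, if it has one there. This satisfies at least $e(C)/4$ constraints in expectation, and conditional expectations derandomize it. So it suffices to maximize $e(C)$ over consistent boxes. Let $\mathrm{OPT}$ denote this maximum.

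### 6.1 Reduction to one round

Split an optimal box by dyadic degree classes, and take the piece $S$ with the most edges. Put $H=E\cap S$ and $k_i=|S_i|$. For some $L=\operatorname{polylog}n$, we have $|H|\ge\mathrm{OPT}/L$, and every vertex of $S_i$ has degree at most $2L|H|/k_i$ in $S$. We try all values of $k_1,k_2$. Define the *width* of a box by $\omega(C)=\max_i|C_i|/k_i$.

**Claim.** If the current edge set contains at least half of $H$, we can find a consistent box $C$ with
$$e(C)/\omega(C)\ge\rho:=|H|\,n^{-(1-1/\sqrt2)-O(1/m)}.$$

Given the claim, repeat the following until no edges remain. Run the procedure of the claim to get $C$, and drop its vertices of degree zero. On each side, delete all edges touching a variable that $C$ uses on that side.

The sidewise union of the boxes found is consistent. While the total width is at most $1/(8L)$, at most half of $H$ has been deleted, so the claim applies. The union therefore has at least $\rho/(8L)$ edges, which proves Theorem 4.

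### 6.2 Proof of the claim

Use the refiner that partitions each side by the dyadic class of the number of labels a variable has on that side. If side $i$ of a chain box $B$ uses $s_i$ variables, then each of them has at most $2|B_i|/s_i$ labels there.

On each side in turn, keep only the label of highest current degree for each variable. This gives a consistent box $C$ with $|C_i|=s_i$ and $e(C)\ge e(B)s_1s_2/(4|B_1||B_2|)$. Hence
$$\frac{e(C)}{\omega(C)}\ge\frac{e(B)}{4|B_1||B_2|}\min(k_1s_2,\ k_2s_1).\tag{8}$$
We return the best such $C$ over all boxes in all chains.

Take the chain given by Theorem 5 for the surviving part of $H$. For $1\le j<m$, define $a_j,b_j,\lambda_j$ by
$$\lambda_j+a_j=x_{j,1}-x_{j+1,1},\qquad\lambda_j+b_j=x_{j,2}-x_{j+1,2},\qquad\lambda_j+a_j+b_j=e_j-e_{j+1}+2\delta .$$
By (1), $a_j,b_j\ge0$. For the box $B=B^J$, (2)–(4) give the following, each up to an additive $O(1/m)$:
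$$\log|H|\le\sum_jt_j(\lambda_j+a_j+b_j),\qquad\log\frac{|B_1||B_2|}{e(B)}=\sum_{j\ge J}\lambda_j,$$
$$\log k_1\ge\sum_jt_j(\lambda_j+a_j),\qquad\log s_1\ge\sum_{j\ge J}t_j(\lambda_j+a_j).$$
The last inequality uses the fact that the vertices of $\pi_1H$ belong to distinct variables. The same bounds hold for $k_2,s_2$ with $b_j$ in place of $a_j$.

Substituting into (8) gives $\log\big(e(C)/\omega(C)\big)\ge\log|H|-F_J-O(1/m)$, where
$$F_J=M_J+\sum_{j\ge J}(1-t_j)\lambda_j,\qquad M_J=\max\Big(\sum_{j<J}t_ja_j,\ \sum_{j<J}t_jb_j\Big).$$
The claim now follows from the next lemma.

**Lemma 8.** Suppose $a_j,b_j\ge0$. Suppose also that each of the sequences $\lambda_j+a_j$ and $\lambda_j+b_j$ is nonnegative and has sum at most $1$. Then $\ell:=\min_{1\le J\le m}F_J\le1-1/\sqrt2$.

**Proof.** Assume $\ell>0$. We have $M_1=0$ and $M_m=F_m\ge\ell$. Let $N$ be the first index with $M_N\ge\ell$. Put
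$$D_j=\min(M_{j+1},\ell)-\min(M_j,\ell).$$
The $D_j$ are nonnegative, sum to $\ell$, and vanish for $j\ge N$.

Let $\lambda'_j=\lambda_j$ for $j<N$ and $\lambda'_j=\max(\lambda_j,0)$ for $j\ge N$. For every $J$,
$$\sum_{j\ge J}(1-t_j)\lambda'_j\ge\sum_{j\ge J}D_j .$$
For $J<N$ this follows from $F_J\ge\ell$, and for $J\ge N$ the right side is zero. Since $1/(1-t_j)$ is increasing, summation by parts gives $\sum_j\lambda'_j\ge\sum_jD_j/(1-t_j)$.

For $j\ge N$ we have $\lambda'_j\le\min(\lambda_j+a_j,\lambda_j+b_j)$. Hence
$$\sum_j\frac{D_j}{1-t_j}+\sum_{j<N}a_j\le1,\qquad\sum_j\frac{D_j}{1-t_j}+\sum_{j<N}b_j\le1.\tag{9}$$

Give each $j<N$ type $a$ or type $b$ according to which sum attains $M_{j+1}$, breaking ties arbitrarily. Then $D_j\le t_ja_j$ for type $a$, and $D_j\le t_jb_j$ for type $b$. By symmetry, assume that $N-1$ has type $a$. Let $j_0,\dots,N-1$ be the maximal final run of type $a$, and put $s=t_{j_0}$. Then
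$$\sum_{j\le j_0}t_ja_j=M_{j_0+1}\ge\sum_{j\le j_0}D_j,\qquad\sum_{j<j_0}t_jb_j=M_{j_0}=\sum_{j<j_0}D_j .$$

For $j\le j_0$, write $a_j=t_ja_j/s+t_ja_j(1/t_j-1/s)$, and likewise for $b_j$. Both terms are nonnegative. This yields
$$\sum_{j<N}a_j\ge\sum_{\text{type }a}\frac{D_j}{t_j}+\sum_{\text{type }b}\frac{D_j}s,\qquad\sum_{j<N}b_j\ge\sum_{\text{type }b}\frac{D_j}{t_j}+\sum_{\text{type }a,\ j<j_0}\frac{D_j}s .$$

Add the two inequalities in (9) with weights $1-w$ and $w$. We obtain $\sum_{j<N}c_jD_j\le1$, where
$$c_j=\frac1{1-t_j}+\begin{cases}w/t_j+(1-w)/s&\text{for type }b,\\ (1-w)/t_j+w/s&\text{for type }a\text{ and }j<j_0,\\ (1-w)/t_j&\text{for }j\ge j_0.\end{cases}$$
We bound these using $\frac1{1-t}+\frac ct\ge(1+\sqrt c)^2$.

- If $s\ge5/8$, take $w=1/2$. In the first two cases, $c_j\ge(1+1/\sqrt2)^2+1/2=2+\sqrt2$. In the third case $t_j\ge5/8$, where the expression is increasing, so $c_j\ge8/3+4/5>2+\sqrt2$.
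- If $s<5/8$, take $w=1/4$. In the first case, $c_j\ge9/4+6/5>2+\sqrt2$. In the other two, $c_j\ge(1+\sqrt3/2)^2>2+\sqrt2$.

Thus $\ell=\sum_jD_j\le1/(2+\sqrt2)=1-1/\sqrt2$. ∎

## 7. What remains open

The exponent in our running time is $(r/\varepsilon)^{O(r/\varepsilon)}$, whereas [2] needs only $O(1/\varepsilon)$ for Densest $k$-Subgraph. It is open whether the norms in Theorem 1 have a constant-factor approximation, even in quasi-polynomial time. We do not claim that the exponents in Theorems 3 and 4 are optimal.
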